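\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\operatorname{ad}}
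\newcommand{\fl}{\mathrm{fl}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\phz}{\varphi}

\title{Crystalline deformation rings in the non-resonant case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd and $K/\Qp$ unramified. We describe the crystalline deformation rings of an arbitrary $\rhobar:G_K\to\GL_n(\F)$ for regular Hodge--Tate weights satisfying an explicit congruence condition. The condition allows weights of size up to about $p^2$. For fixed $n$ and $[K:\Qp]$ it holds for all but a proportion $O(1/p)$ of the Serre weights. Every mod $p$ Wach module with such weights lifts to characteristic zero. The deformation ring is then a complete intersection, and it is formally smooth if the weights are distinct modulo $p$. For such distinct weights we identify every non-zero deformation ring, up to formal variables, with a completed local ring of an explicit degeneration of a product of flag varieties. The main step is a dimension estimate for the monodromy condition modulo $p$.
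\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/\Qp$ be a finite extension and let $\rhobar:G_K\to\GL_n(\F)$ be a representation over a finite field of characteristic $p$. For a Hodge type $\mu$, Kisin \cite{Ki} constructed a quotient $R^\mu_{\rhobar}$ of the framed deformation ring whose points are the crystalline lifts of type $\mu$. The weight part of Serre's conjecture is concerned with when these rings are non-zero, and the Breuil--M\'ezard conjecture with their special fibers. Automorphy lifting theorems depend on their components and singularities. All three lead to the following problem, whose first half is the opening question of \cite{BGK}.

\begin{ques}\label{question}
For which $\mu$ is $R^\mu_{\rhobar}$ non-zero, and what is its structure?
\end{ques}

Suppose that $K$ is unramified and that the weights at each embedding lie in an interval of length $h$. Fontaine--Laffaille theory answers the question for $h\le p-2$ (\cite{FL}, \cite{CHT}), and Breuil--Kisin modules have been used to reach $h\le p$ (\cite{GLS}, \cite{Ba1}). The Hodge types attached to Serre weights, however, have $h$ as large as $(n-1)p$. The obstacle in this range is the monodromy condition, which singles out the crystalline objects among the $\phz$-modules of finite height.

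The usual way around it is to trade a large weight for a generic tame inertial type. Levin and Morra \cite{LM} did this for ordinary $\rhobar$ of dimension three. They solved the monodromy condition modulo $p$ and deduced that a potentially crystalline deformation ring is formally smooth, provided that it is non-zero. Le, Le~Hung, Levin and Morra \cite{LLHLM} later found local models for generic tame types in every dimension, for weights which are small compared to $p$. For crystalline representations of large weight, Bhatt, Gee and Kisin \cite{BGK} give a necessary condition on $\rhobar^{\mathrm{ss}}$. Here we treat the crystalline rings directly, with no hypothesis on $\rhobar$.

From now on $p$ is odd and $K$ is unramified of degree $f$. We fix a regular Hodge type $\mu=(\mu_j)_{j\in\Z/f}$, where $\mu_j=(\mu_{j,1}>\dots>\mu_{j,n})$, and we put
\[
h=\max_j(\mu_{j,1}-\mu_{j,n}),\qquad m=\Big\lfloor\frac{h}{p-1}\Big\rfloor,\qquad d=\frac{n(n-1)}2 .
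\]
We call $\mu$ \emph{non-resonant} if
\begin{equation}\label{nonres}
\mu_{j,a}-\mu_{j,b}\not\equiv i \pmod p\qquad\text{for all } j,a,b \text{ and all } 1\le i\le m .
\end{equation}
We call it \emph{strongly non-resonant} if moreover the entries of each $\mu_j$ are distinct modulo $p$. Both conditions are automatic when $h\le p-2$. For fixed $n$ and $f$, both hold for all but a proportion $O(1/p)$ of the Hodge types of Serre weights. The type $((n-1)p,\dots,p,0)$ of the Steinberg weight is non-resonant when $p>n$.

A \emph{Wach module} of $\rhobar$ is a $\Gamma$-stable lattice in its $(\phz,\Gamma)$-module on whose closed fiber $\Gamma$ acts trivially. Its \emph{type} records the elementary divisors of Frobenius (Definition \ref{def wach}). Our first result extends the lifting and smoothness theorems of Fontaine--Laffaille theory.

\begin{theo}\label{theo1}
Let $\mu$ be non-resonant, and suppose that $\rhobar$ has a Wach module of type $\mu$. Then $R^\mu_{\rhobar}$ is non-zero and is a complete intersection. If $\mu$ is strongly non-resonant, then $R^\mu_{\rhobar}$ is formally smooth of relative dimension $n^2+fd$.
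\end{theo}

The type of a Wach module can drop on reduction modulo $p$, so this does not cover every $\rhobar$ with a lift. What survives is a weaker property, being \emph{$\mu$-bounded} (Definition \ref{def bounded}). To treat all $\rhobar$, let $\Gr$ be the affine Grassmannian of $\GL_n$ in a variable $q$ over the coefficient ring $\cO$. Let $\bM_j\subset\Gr$ be the Zariski closure of the following translate of a flag variety in the generic fiber:
\begin{equation}\label{model}
(p-pq^{p-1}+q^p)^{-\mu_{j-1}}\cdot\GL_n\cdot q^{\mu_j}.
\end{equation}
Then $\bM=\prod_j\bM_j$ is a flat projective $\cO$-scheme of relative dimension $fd$.

\begin{theo}\label{theo2}
Let $\mu$ be strongly non-resonant and let $\rhobar$ be arbitrary. Then $\rhobar$ has at most one $\mu$-bounded Wach module, and if it has none then $R^\mu_{\rhobar}=0$. If it has one, let $z\in\Gr^f(\F)$ be the point given by its Frobenius in normalized bases $($\S\ref{sec model}$)$. Then $R^\mu_{\rhobar}\ne0$ if and only if $z\in\bM$. In that case $R^\mu_{\rhobar}$ and $\widehat{\cO}_{\bM,z}$ become isomorphic after adjoining formal variables. Every closed point of $\bM$ arises in this way.
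\end{theo}

Theorem \ref{criterion} gives a criterion of the same kind, with a larger model, for all non-resonant $\mu$. Corollary \ref{ordinary} shows that for such $\mu$ either all lifts of $\rhobar$ are ordinary or none is, in analogy with the second main theorem of \cite{LM}.

We now describe the proof. Wach modules with a finite level structure are classified by a formal scheme $\cW$ of finite type. Counting equations gives a lower bound for the dimension of the part of $\cW$ that concerns us. If the special fiber has smaller dimension, then each point of that part lifts. A computation modulo $p$, as in \cite{LM}, therefore proves the existence of lifts as well.

Modulo $p$ the action of $\Gamma$ has a residue $\Theta$, and \eqref{nonres} ensures that $\Theta$ determines the action to the precision we need. The space of solutions of the monodromy condition becomes too large when $\Theta$ is degenerate. But each solution has a residue of its own, which must be the residue at the next embedding. Proposition \ref{key} shows that these two effects cancel.

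Several ingredients have precedents.
\begin{itemize}
\item Approximation of the action of $\Gamma$ on Wach modules goes back to \cite{Be} and \cite{BLZ}.
\item Lifts and flatness are deduced from dimension estimates in \cite{EG} and \cite{BLL}.
\item Degenerations of flag varieties serve as local models in \cite{LLHLM} and \cite{Ba2}.
\item Lemma \ref{curvature} is a form, for Wach modules, of the fact that $\Theta^p-\Theta$ shifts the Hodge filtration by $p$. This is due to Bhatt and Lurie (\cite{Bh}; see also \cite{GL} and \cite{BGK}).
\item Proposition \ref{key} adapts the description of affine Springer fibers by Hessenberg varieties in \cite{GKM}.
\item Proposition \ref{unique} and Lemma \ref{normal} imitate classical facts on non-resonant regular singular connections.
\end{itemize}

\begin{rmk}
We do not answer Question \ref{question} for resonant $\mu$ or for ramified $K$. Some hypothesis like \eqref{nonres} is needed in our statements: see Remark \ref{sharp}.
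\end{rmk}

In \S2 we set up Wach modules and prove their uniqueness. In \S3 we construct $\cW$ and count its equations. The dimension estimate is proved in \S4, and the results on deformation rings in \S5.

\subsection{Notations}
The coefficient field $E/\Qp$ is finite and contains $K$. It has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$, and we enlarge it when convenient. We write $\cO'$ for the integers of a varying finite extension of $E$, and $k=\overline{\F}$. The embeddings $K\to E$ are indexed by $\Z/f$ so that Frobenius takes the component $j-1$ to the component $j$. The cyclotomic character has Hodge--Tate weight $1$.

For $\nu\in\Z^n$ we write $x^\nu=\mathrm{Diag}(x^{\nu_1},\dots,x^{\nu_n})$. For an $\cO$-algebra $R$ put $\Lambda=R[[q]]^n$, so that $\Gr(R)$ is the set of lattices in $\Lambda[1/q]$. If $\nu_1\ge\dots\ge\nu_n$, the Schubert cell $\Gr^\nu$ consists of the lattices which are locally of the form $gq^\nu\Lambda$ with $g\in\GL_n(R[[q]])$. It is smooth over $\cO$ of relative dimension $\sum_{a<b}(\nu_a-\nu_b)$.

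We use the following properties of $R^\mu_{\rhobar}$ (\cite[Corollary 2.7.7, Theorem 3.3.8]{Ki}). It is a reduced $\cO$-flat quotient of the framed deformation ring $R^\square_{\rhobar}$, of relative dimension $n^2+fd$ if it is non-zero. A map from $R^\square_{\rhobar}$ to a finite $E$-algebra factors through it exactly when the associated representation is crystalline of Hodge type $\mu$.

\section{Integral $p$-adic Hodge theory}

This section recalls Wach modules in a convenient coordinate, and shows that non-resonance makes them unique.

\subsection{Wach modules}
Identify the formal multiplicative group with the Lubin--Tate group of $pX+X^p$. Then $\phz(X)=pX+X^p$, and $a\in\Gamma=\Zp^\times$ acts on $\Zp[[X]]$ by $X\mapsto[a](X)$. The torsion subgroup $\Delta\subset\Gamma$ acts by scaling $X$, with invariants $\Zp[[u]]$, where $u=X^{p-1}$. Put $q=u+p$, so that
\[
\phz(u)=uq^{p-1},\qquad \phz(q)=p-pq^{p-1}+q^p .
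\]
Let $\gamma=[1-p]$, which topologically generates $1+p\Zp$. The maps $\phz$ and $\gamma$ always act trivially on coefficients.

\begin{lem}\label{gamma}
We have $\gamma(u)=u+uq\,c(u)$ with $c\in\Zp[[u]]$ and $c(-p)=1$. Moreover $\gamma(u)\equiv u+u^2$ modulo $(p,u^4)$.
\end{lem}
\begin{proof}
As $\gamma$ fixes the $p$-torsion points, $uq$ divides $\gamma(u)-u$. This defines $c$, and $\gamma(q)=q(1+uc)$. At $u=0$ the series $\gamma(u)/u$ has the value $1+pc(0)=(1-p)^{p-1}$, which is $1+p$ modulo $p^3$. Now evaluate $\gamma(\phz(u))/\phz(u)=\phz(\gamma(u)/u)$ at $u=-p$. We get $(1-pc(-p))^{p-1}=(1-p)^{p-1}$, whence $c(-p)=1$. Thus $pc'(0)\equiv c(0)-c(-p)\equiv0$ modulo $p^2$, and $c\equiv1$ modulo $(p,u^2)$.
\end{proof}

\begin{defi}\label{def wach}
Let $A$ be a complete local Noetherian $\cO$-algebra with finite residue field. A \emph{Wach module} $M$ over $A$ consists of free $A[[u]]$-modules $M_j$ of rank $n$, for $j\in\Z/f$, together with
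\begin{enumerate}
\item a semilinear action of $\gamma$ on $M_j$ which is trivial on $M_j/uM_j$;
\item a $\gamma$-equivariant isomorphism $\phz^*M_{j-1}[1/q]\cong M_j[1/q]$.
\end{enumerate}
We write $\nabla=u^{-1}(\gamma-1)$, an $A$-linear operator on $M_j$.

In bases $e_j$, define matrices by $\gamma(e_j)=e_jG_j$ and $e_j=\phz(e_{j-1})P_j$. Then $G_j\equiv1$ modulo $u$, and
\begin{equation}\label{commute}
G_j=P_j^{-1}\phz(G_{j-1})\gamma(P_j).
\end{equation}
We say that $M$ has \emph{type} $\mu$ if $P_j\Lambda\in\Gr^{\mu_j}(A)$ for all $j$.
\end{defi}

The action of $\gamma$ extends continuously to $1+p\Zp$, because $\gamma-1$ is topologically nilpotent. After extending scalars to $A[[X]]$ we get a Wach module in the usual sense, and we recover $M$ by taking $\Delta$-invariants. If $A$ is finite, inverting $X$ gives an \'etale $(\phz,\Gamma)$-module. By Fontaine's equivalence \cite{Fo} it is $D(\rho)$ for a representation $\rho$ on a free $A$-module of rank $n$. We then call the lattice $M\subset D(\rho)^\Delta$ a \emph{Wach module of $\rho$}. For general $A$ we pass to the limit.

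\begin{theo}[{\cite[\S\S III.2 and III.4]{Be}}]\label{berger}
If $A$ is finite flat over $\cO$, the representation attached to a Wach module over $A$ is crystalline. Every crystalline $\rho:G_K\to\GL_n(\cO')$ has a unique Wach module $M$. Its Hodge type at $j$ is the dominant $\nu_j$ with $P_j\Lambda\in\Gr^{\nu_j}(\cO'[1/p])$, and $D_{\mathrm{cris}}(\rho)=(M/uM)[1/p]$ as a $\phz$-module.
\end{theo}

\subsection{The monodromy condition}
The operators $\gamma$ and $\nabla_0=u^{-1}(\gamma-1)$ preserve each $q^i\cO[[u]]$, so they extend to $R(\!(q)\!)$ for every $\cO$-algebra $R$. Let $G=1+uH$, where $H$ has entries in $R[u]$, or in $R[[u]]$ if $R$ is $p$-adically complete. We define an operator on $\Lambda[1/q]$ by
\[
\nabla_G=\nabla_0+q^{p-1}\phz(H)\gamma,\qquad\text{so that}\quad u\nabla_G=\phz(G)\gamma-1 .
\]
For $a\in R(\!(q)\!)$ it satisfies $\nabla_G(xa)=\nabla_G(x)\gamma(a)+x\nabla_0(a)$. In a Wach module, $M_j$ is the lattice $P_j\Lambda$ and $\nabla=\nabla_{G_{j-1}}$. The \emph{monodromy condition} on a lattice is that it be stable under $\nabla_G$.

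For $i\in\Z$ put $[i]=(1-(1-p)^i)/p$. The map $i\mapsto[i]$ is injective, and $[i]\equiv i$ modulo $p$.

\begin{lem}\label{triangular}
Let $L=gq^\nu\Lambda$ with $g\in\GL_n(R[[q]])$ and $\nu$ dominant, and put $B=g^{-1}\nabla_G(g)$. Then $B\equiv0$ modulo $q$. The lattice $L$ is $\nabla_G$-stable if and only if $q^{\nu_a-\nu_b}$ divides $B_{ab}$ for all $a<b$. In that case the matrix of $\nabla_G$ on $L/qL$ in the basis $gq^\nu$ is upper triangular, with diagonal entries $[\nu_a]$.
\end{lem}
\begin{proof}
Lemma \ref{gamma} gives $\nabla_G\Lambda\subset q\Lambda$, and $q^{-i}\nabla_0(q^i)\equiv[i]$ modulo $q$. The matrix of $\nabla_G$ in the basis $gq^\nu$ is $q^{-\nu}B\gamma(q)^\nu+q^{-\nu}\nabla_0(q^\nu)$, and $\gamma(q)/q$ is a unit.
\end{proof}

\begin{defi}\label{def bounded}
Put $\chi_j(T)=\prod_a(T-[\mu_{j,a}])$. A Wach module is \emph{$\mu$-bounded} if, for all $j$,
\[
q^{\mu_{j,1}}\phz^*M_{j-1}\subset M_j\subset q^{\mu_{j,n}}\phz^*M_{j-1}
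\]
and $\nabla$ has characteristic polynomial $\chi_j$ on $M_j/qM_j$.
\end{defi}

This property is stable under base change. By Lemma \ref{triangular} it holds for Wach modules of type $\mu$. By the same lemma and Theorem \ref{berger}, a Wach module over $\cO'$ is $\mu$-bounded if and only if its representation has Hodge type $\mu$.

\emph{From now on, except in Remark \ref{sharp}, we assume that $\mu$ is non-resonant.}

\begin{prop}\label{unique}
A representation $\rho$ over a finite local $\F$-algebra has at most one $\mu$-bounded Wach module.
\end{prop}
\begin{proof}
Let $M$ and $M'$ be two, regarded as $\F[[u]]$-lattices in $D(\rho)^\Delta$. Here $q=u$ and $\phz(u)=u^p$. Let $i_j$ be the least integer with $u^{i_j}M'_j\subset M_j$. The bounds give $u^{i_j+h}\phz^*M'_{j-1}\subset\phz^*M_{j-1}$, that is, $pi_{j-1}\le i_j+h$. Hence $i_j\le m$ for all $j$.

Multiplication by $u^{i_j}$ induces a non-zero map $M'_j/uM'_j\to M_j/uM_j$ which takes $\nabla+i_j$ to $\nabla$. So $i_j$ is congruent to a difference of two entries of $\mu_j$, and \eqref{nonres} forces $i_j\le0$. Thus $M'\subset M$, and we conclude by symmetry.
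\end{proof}

By Galois descent, the existence of a $\mu$-bounded Wach module of $\rhobar$ is therefore unaffected by enlarging $\F$.

\section{Moduli of Wach modules}

The aim of this section is to classify $\mu$-bounded Wach modules by finitely many equations.

Put $I=u^{m+1}q$. This polynomial generates a $\gamma$-stable ideal, and it reduces to $u^{m+2}$ modulo $p$. Since $(p-1)(m+1)\ge h+1$, we have
\begin{equation}\label{contract}
q^{-h}\phz(I)\in I\phz(q)\,\cO[[u]],\qquad \phz(q)\in(p,u).
\end{equation}
Define smooth $\cO$-schemes $\cB$ and $\cK$ by
\[
\cB(R)=\{G\in\Mat_n(R[u]/I): G\equiv1 \bmod u\},\qquad \cK(R)=\GL_n(R[u]/I).
\]
Let $\beta$ and $\kappa$ be their relative dimensions. The group $\cK$ acts on the affine space $\cB$ by $G\cdot g=g^{-1}G\gamma(g)$.

Changing $G$ by a multiple of $I$ changes $\nabla_G$ by a multiple of $q^{h+1}$. We can therefore define a closed subscheme $\cH_j\subset\cB\times\Gr$, of finite type, by the following conditions on a pair $(G,L)$:
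\[
q^{\mu_{j,1}}\Lambda\subset L\subset q^{\mu_{j,n}}\Lambda,\qquad \nabla_GL\subset L,\qquad \det(T-\nabla_G\mid L/qL)=\chi_j(T).
\]
Let $\cH_j^\circ=\cH_j\cap(\cB\times\Gr^{\mu_j})$, and let $\cH_j^{\fl}$ be the reduced closure of the generic fiber of $\cH_j$.

\begin{lem}\label{count}
Locally, $\cH^\circ_j$ is defined by some number $s$ of equations in a smooth $\cO$-scheme of relative dimension $s+\beta+d$. Every irreducible component of $\cH^{\fl}_j$ has relative dimension at least $\beta+d$.
\end{lem}
\begin{proof}
By Lemma \ref{triangular}, $\cH_j^\circ$ is locally defined in $\cB\times\Gr^{\mu_j}$ by $\mu_{j,a}-\mu_{j,b}-1$ equations for each $a<b$. The same lemma shows that in characteristic zero the polynomial $\chi_j$ determines the Schubert cell. So the generic fibers of $\cH_j$ and $\cH_j^\circ$ have the same points, which gives the second assertion.
\end{proof}

Let $R$ be an $\cO$-algebra in which $p$ is nilpotent. If $(G,L)\in\cH_j(R)$, then $\phz(G)\gamma$ acts on $L/IL$, trivially modulo $u$. By \eqref{contract} this action depends only on $G$ modulo $I$. Let $\cW(R)$ be the set of tuples $(G_j,L_j,b_j)_{j\in\Z/f}$ such that
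\begin{enumerate}
\item $(G_{j-1},L_j)\in\cH_j(R)$;
\item $b_j$ is a basis of $L_j/IL_j$ over $R[u]/I$;
\item the matrix of $\phz(G_{j-1})\gamma$ in the basis $b_j$ is $G_j$.
\end{enumerate}
Thus $\cW$ is a $p$-adic formal scheme of finite type. It is defined by the $f\beta$ equations (3) inside a $\cK^f$-torsor over the completion of $\prod_j\cH_j$. Replacing $\cH_j$ by $\cH_j^\circ$ or $\cH_j^{\fl}$ defines $\cW^\circ$ and $\cW^{\fl}$.

\begin{prop}\label{moduli}
Let $A$ be a local $\cO$-algebra of finite cardinality. Then $\cW(A)$ is the set of isomorphism classes of $\mu$-bounded Wach modules over $A$ equipped with bases of the $M_j/IM_j$. These objects have no non-trivial automorphisms.
\end{prop}
\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $A[[u]]$. Suppose that $P\Lambda$ and $P'\Lambda$ both lie between $q^{\mu_{j,1}}\Lambda$ and $q^{\mu_{j,n}}\Lambda$. By \eqref{contract},
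\begin{equation}\label{contract2}
Z\in I\mathfrak n^r\Mat_n\quad\Longrightarrow\quad P^{-1}\phz(Z)P'\in I\mathfrak n^{r+1}\Mat_n .
\end{equation}

Given a Wach module with bases modulo $I$, lift the bases and form the point $(G_j,P_j\Lambda,P_j)_j$. Another lift replaces $P_j$ by $\phz(g_{j-1})^{-1}P_jg_j$, where all $g_j\equiv1$ modulo $I$. By \eqref{contract2} this lies in $P_j(1+I\Mat_n)$, so the point of $\cW(A)$ is unchanged.

Conversely, given a point of $\cW(A)$, lift $b_j$ to a basis $P_j$ of $L_j$. The right side of \eqref{commute} defines a self-map of the set of lifts of $(G_j)_j$ to $A[[u]]$. It is a contraction by \eqref{contract2}, and its unique fixed point gives a Wach module.

Another lift of $b_j$ has the form $P_jy_j$ with $y_j\equiv1$ modulo $I$. By \eqref{contract2} again, the equations $g_j=P_j^{-1}\phz(g_{j-1})P_jy_j$ have a unique solution with $g_j\equiv1$ modulo $I$. This is the unique isomorphism of $\phz$-modules respecting the bases modulo $I$. It commutes with $\gamma$, by the uniqueness of the fixed point above.
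\end{proof}

\section{Monodromy on the special fiber}

In this section we work over $k$, so that $q=u$ and $\phz(u)=u^p$. The main result is Theorem \ref{dimension}. Write $\fg=\Mat_n(k)$. The \emph{residue} of $G=1+u\Theta+\cdots$ is $\Theta\in\fg$. The residue of a $\nabla_G$-stable lattice $L$ is the endomorphism $\nabla_G$ of $L/uL$. We call $\Theta$ non-resonant if $i+\ad\Theta$ is invertible for $1\le i\le m$. By \eqref{nonres}, this holds if $\Theta$ has characteristic polynomial $\chi_j$.

\subsection{Three lemmas}

\begin{lem}\label{normal}
Let $R$ be $k$ or $k[\epsilon]/(\epsilon^2)$. Two elements of $\cB(R)$ with conjugate non-resonant residues lie in the same $\cK(R)$-orbit.
\end{lem}
\begin{proof}
We may assume that both residues equal $\Theta$. If $g=1+u^iZ$, then
\[
g^{-1}G\gamma(g)\equiv G+u^{i+1}(i+\ad\Theta)Z\pmod{u^{i+2}} .
\]
Taking $i=1,\dots,m$ in turn, we match the coefficients of $u^2,\dots,u^{m+1}$.
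\end{proof}

\begin{lem}\label{curvature}
There are $c_i\in\F_p$, for $i\in\Z$, with $c_{pl}=l$ and with the following property. If $G$ has any rank and residue $\Theta$, then for all $x\in\Lambda$
\begin{align*}
\nabla_G(u^ix)&\equiv iu^ix &&\pmod{u^{i+1}\Lambda},\\
(\nabla_G-\nabla_G^p)(u^ix)&\equiv u^{i+p}(\Theta+c_i)x&&\pmod{u^{i+p+1}\Lambda}.
\end{align*}
\end{lem}
\begin{proof}
By Lemma \ref{gamma}, $\nabla_0(u^i)=iu^i+\binom i2u^{i+1}+\cdots$. Also $\nabla_G=\nabla_0+u^{p-1}\Theta\gamma$, up to an operator which raises the $u$-adic order by at least $2p-1$. This gives the first congruence. Hence
\[
N=\nabla_G-\nabla_G^p=-\prod_{a\in\F_p}(\nabla_G-a)
\]
raises the order by at least $p$. So we may take $x\in k^n$, and it is enough to compute $Nw$ for one vector $w$ with leading term $u^ix$.

Solving term by term, we find $w_0=u^i(1-\binom i2u+\cdots)\in\F_p(\!(u)\!)$ with $(\nabla_0-i)w_0\equiv c_iu^{i+p}$ modulo $u^{i+p+1}$. This defines $c_i$. Put $w=w_0x+u^{i+p-1}\Theta x$. Since $2p-2\ge p+1$, we have modulo $u^{i+p+1}$
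\begin{align*}
(\nabla_G-i)(w_0x)&\equiv c_iu^{i+p}x+\Big(u^{i+p-1}+\big(i-\tbinom i2\big)u^{i+p}\Big)\Theta x,\\
(\nabla_G-i)(u^{i+p-1}\Theta x)&\equiv\Big(-u^{i+p-1}+\tbinom{i-1}2u^{i+p}\Big)\Theta x .
\end{align*}
The sum is $u^{i+p}(\Theta+c_i)x$. The remaining factors of $N$ multiply it by $-(p-1)!=1$, which proves the second congruence.

Finally $c_0=0$, as we can take $w_0=1$. The operator $u^{-pl}\nabla_0u^{pl}$ is $\nabla_G$ for $G=(\gamma(u)/u)^l$, whose residue is $l$. Hence $c_{pl}=l$.
\end{proof}

We also apply this lemma to the adjoint action of $G$, that is, to the operator
\[
\mathsf T(Z)=u^{-1}\big(\phz(G)\gamma(Z)\phz(G)^{-1}-Z\big)
\]
on $\fg(\!(u)\!)$. Its residue is $\ad\Theta$. Since $\mathsf T-\mathsf T^p=\mathsf T(1-\mathsf T^{p-1})$, we obtain for $Z\in\fg$:
\begin{equation}\label{leading}
\begin{aligned}
&u^iZ \text{ is a leading term in } \mathsf T(u^i\fg[[u]]) \text{ if } p\nmid i;\\
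&u^{p(l+1)}(l+\ad\Theta)Z \text{ is a leading term in } \mathsf T(u^{pl}\fg[[u]]).
\end{aligned}
\end{equation}
If $L$ is $\nabla_G$-stable, then $\mathsf T$ preserves each $u^i\End(L)$.

\begin{lem}\label{half}
Let $C\subset\fg$ be a conjugacy class, $\fb$ a Borel subalgebra and $y\in\fg$. Then $\dim C\cap(y+\fb)\le\frac12\dim C$.
\end{lem}
\begin{proof}
For $C$ nilpotent and $y=0$ this is a theorem of Steinberg and Spaltenstein \cite{Sp}. For a subvariety $V\subset\fg$ of positive dimension, let $V_\infty\subset\fg$ be the cone over the points at infinity of its projective closure. Then $\dim V_\infty=\dim V$. The coefficients of the characteristic polynomial are homogeneous and constant on $C$. So $C_\infty$ is a finite union of nilpotent classes of dimension at most $\dim C$. It remains to note that $(C\cap(y+\fb))_\infty\subset C_\infty\cap\fb$.
\end{proof}

\subsection{Stable lattices in a Schubert cell}
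Fix $G$ with non-resonant residue $\Theta$, and a dominant $\nu$ with $\nu_1-\nu_n\le h$. Let $\fg_i$ be the span of the matrix units $e_{ab}$ with $\nu_a-\nu_b=i$. For a lattice $L$ put $\cA_L=\fg[[u]]\cap\End(L)$. If $L=gu^\nu\Lambda$, then $g^{-1}\cA_Lg=\prod_{i\ge0}u^i\fg_{\le i}$, which we denote by $\cA_\nu$.

Let $P$ be a basis of $L$ and put $G'=P^{-1}\phz(G)\gamma(P)$. Replacing $P$ by $(1+\epsilon Z)P$, where $\epsilon^2=0$, replaces $G'$ by
\begin{equation}\label{variation}
\big(1+\epsilon\,uP^{-1}\mathsf T(Z)P\big)G' .
\end{equation}

\begin{prop}\label{key}
Let $C$ be the conjugacy class of $\Theta$, and let $C'$ be any conjugacy class. Let $Y\subset\Gr^\nu_k$ be the variety of $\nabla_G$-stable lattices with residue in $C'$. Then
\[
\dim Y\le d+\tfrac12(\dim C'-\dim C).
\]
\end{prop}
\begin{proof}
Let $\widetilde Y$ be the preimage of $Y$ in the variety $\GL_n(k[[u]])/(1+u\cA_\nu)$ under $g\mapsto gu^\nu\Lambda$. As $\cA_\nu/u\cA_\nu$ has dimension $n^2$, we have $\dim\widetilde Y=\dim Y+n^2$. To $g\in\widetilde Y$, with lattice $L$, we attach two matrices:
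\[
S=g(0)^{-1}\Theta g(0)\in C,\qquad S'=\text{the residue of $L$ in the basis $gu^\nu$}\in C' .
\]
Put $e=\dim\fg_{\ge p}$. We bound the image and the fibers of $g\mapsto(S,S')$.

\emph{The image.} Let $(n_{ab})$ be the matrix whose columns express $(\nabla_G-\nabla_G^p)(gu^\nu)$ in the basis $gu^\nu$. It is integral, and it reduces to $S'-S'^p$ modulo $u$. By Lemma \ref{curvature},
\[
n_{ab}\in u^{p-(\nu_a-\nu_b)}\big(S_{ab}+uk[[u]]\big)\qquad(a\ne b).
\]
Hence $S\in\fg_{\le p}$, and the component of $S$ in $\fg_p$ equals that of $S'-S'^p$.

The matrix $S'$ is upper triangular by Lemma \ref{triangular}. So by Lemma \ref{half} it varies in a set of dimension at most $\frac12\dim C'$. Once $S'$ is fixed, $S$ lies in a fixed translate of $\fg_{<p}$. The space $\fg_{<p}$ contains the lower triangular Borel subalgebra with codimension $d-e$. By Lemma \ref{half} again, the image has dimension at most
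\[
\tfrac12\dim C'+\tfrac12\dim C+d-e .
\]

\emph{The fibers.} Once $S$ is fixed, $g(0)$ varies in a set of dimension $n^2-\dim C$. Now fix $g(0)$ and $S'$. The remaining condition is $G'\in1+uS'+u^2\fg[[u]]$, where $P=gu^\nu$. By \eqref{variation}, the tangent space of this locus at $g$ is the kernel of $\mathsf T$ on the finite-dimensional space
\[
Q=u\fg[[u]]/u\cA_L .
\]
We may compute the dimension of the cokernel instead.

For the filtration by the images of the $u^i\fg[[u]]$, the $i$-th graded piece of $Q$ is isomorphic to $\fg_{\ge i}$. It vanishes for $i>h$. By \eqref{leading}, the $i$-th graded piece of the cokernel vanishes if $p\nmid i$. It also vanishes if $i=p(l+1)\le h$ with $l\ge1$, because then $l\le m$ and $l+\ad\Theta$ is invertible. Only $i=p$ remains, so the cokernel has dimension at most $e$. The fibers therefore have dimension at most $n^2-\dim C+e$.

Adding the two bounds gives the proposition.
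\end{proof}

\begin{lem}\label{tangent}
Suppose in addition that $\Theta$ has distinct eigenvalues. Then the scheme of $\nabla_G$-stable lattices in $\Gr^\nu_k$ has tangent spaces of dimension at most $d$.
\end{lem}
\begin{proof}
By \eqref{variation}, the tangent space at $L=gu^\nu\Lambda$ is the kernel of $\mathsf T$ on $\fg[[u]]/\cA_L$. The graded pieces of this quotient are the $\fg/\fg_{\le i}$ for $i\ge0$. As in the previous proof, only $i=0$ and $i=p$ can contribute to the cokernel. The first contributes at most $d$.

By \eqref{leading} with $l=0$, the second contributes a quotient of $\fg/(\fg_{\le p}+[S,\fg])$, where $S=g(0)^{-1}\Theta g(0)$. Under the trace pairing, this space is dual to the centralizer of $S$ in $\fg_{<-p}$. That is zero, since no non-zero nilpotent matrix commutes with $S$.
\end{proof}

\begin{theo}\label{dimension}
The special fiber of $\cW$ has dimension at most $f(d+\kappa)$.
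\end{theo}
\begin{proof}
At a point of $\cW(k)$, the residues of $G_j$ and $L_j$ lie in the same conjugacy class $C_j$, which has characteristic polynomial $\chi_j$. There are finitely many choices for the classes $C_j$ and for the Schubert cells containing the $L_j$. Fix one such choice.

By Lemma \ref{normal}, each $G_j$ varies in a single $\cK$-orbit. Given the $G_j$, the lattices $L_j$ vary in a set of dimension at most
\[
\sum_{j\in\Z/f}\Big(d+\tfrac12(\dim C_j-\dim C_{j-1})\Big)=fd,
\]
by Proposition \ref{key}. Given the $G_j$ and the $L_j$, the basis $b_j$ varies in a coset of the stabilizer of $G_j$. The dimensions of the orbit and the stabilizer add up to $\kappa$.
\end{proof}

\section{Crystalline deformation rings}

We now compare $\cW$ with Galois deformation rings and prove the results of the introduction. For an $\cO$-algebra $R$, let $R_{\fl}$ be its largest reduced $\cO$-flat quotient.

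If $R^\mu_{\rhobar}\ne0$, then by reducing the Wach module of a lift we see that $\rhobar$ has a $\mu$-bounded Wach module. So let $\overline M$ be such a module; it is unique by Proposition \ref{unique}. Choose bases modulo $I$, and let $x\in\cW(\F)$ be the resulting point.

\begin{prop}\label{compare}
The lifts of $\rhobar$ equipped with a $\mu$-bounded Wach module are classified by a quotient $R^W$ of $R^\square_{\rhobar}$. We have $(R^W)_{\fl}=R^\mu_{\rhobar}$ and
\begin{equation}\label{smooth equiv}
R^W[[s_1,\dots,s_{f\kappa}]]\cong\widehat\cO_{\cW,x}[[t_1,\dots,t_{n^2}]].
\end{equation}
If $\overline M$ has type $\mu$, the lifts whose Wach module has type $\mu$ are classified by a quotient $R^\circ$ of $R^W$, and \eqref{smooth equiv} holds for $R^\circ$ and $\cW^\circ$.
\end{prop}
\begin{proof}
Consider the functor of pairs $(\rho,M)$ on Artinian local $\cO$-algebras with residue field $\F$. Every such $M$ reduces to $\overline M$. The functor takes a fiber product $A_1\times_{A_0}A_2$, with $A_2\to A_0$ surjective, to the fiber product of sets. Indeed, free modules glue, and the conditions on $M$ are equations on matrices. By Proposition \ref{unique} over $\F[\epsilon]/(\epsilon^2)$, its tangent space injects into that of $R^\square_{\rhobar}$. By Schlessinger's criterion it is pro-represented by a quotient $R^W$ of $R^\square_{\rhobar}$.

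Adding bases of the $M_j/IM_j$ which lift the given ones adjoins $f\kappa$ variables. By Proposition \ref{moduli}, the resulting functor also classifies deformations of $x$ together with a basis of the Galois representation lifting that of $\rhobar$. This proves \eqref{smooth equiv}. If $\overline M$ has type $\mu$, then having type $\mu$ is a closed condition on its deformations which does not depend on bases. This gives $R^\circ$.

Finally, $R^W$ and $R^\mu_{\rhobar}$ have the same $\cO'$-points for every $\cO'$, by the discussion after Definition \ref{def bounded}. Hence $(R^W)_{\fl}=R^\mu_{\rhobar}$.
\end{proof}

\subsection{Existence of lifts}

\begin{theo}\label{ci}
If $\overline M$ has type $\mu$, then $R^\mu_{\rhobar}=R^\circ$, and this ring is a non-zero complete intersection.
\end{theo}
\begin{proof}
By Lemma \ref{count} and the definition of $\cW^\circ$, the ring $\widehat\cO_{\cW^\circ,x}$ is the quotient of a power series ring over $\cO$ in $r+f(d+\kappa)$ variables by $r$ elements, for some $r$. By Theorem \ref{dimension}, these elements together with $\varpi$ form a regular sequence. So $\widehat\cO_{\cW^\circ,x}$ is a non-zero $\cO$-flat complete intersection. The same then holds for $R^\circ$.

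The image of a map from $R^\circ$ to a finite $E$-algebra is finite flat over $\cO$. By Theorem \ref{berger}, the corresponding representation is crystalline of Hodge type $\mu$. As $R^\circ$ is $\cO$-flat, these maps are jointly injective. Hence $R^\circ$ is a quotient of $R^\mu_{\rhobar}$.

Conversely, take an $\cO'$-point of $R^\mu_{\rhobar}$. Its Wach module reduces to $\overline M$. So both the generic and the special point of $P_j\Lambda\in\Gr(\cO')$ lie in $\Gr^{\mu_j}$, and $P_j\Lambda\in\Gr^{\mu_j}(\cO')$. The point therefore factors through $R^\circ$. As $R^\mu_{\rhobar}$ is reduced and $\cO$-flat, the two rings are equal.
\end{proof}

This proves the first part of Theorem \ref{theo1}. For general $\overline M$ we have the following criterion. The condition $x\in\cW^{\fl}$ in it is checked separately at each embedding, on the scheme $\cH_j^{\fl}$.

\begin{theo}\label{criterion}
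The ring $R^\mu_{\rhobar}$ is non-zero if and only if $x\in\cW^{\fl}$. In that case $R^\mu_{\rhobar}$ and $(\widehat\cO_{\cW^{\fl},x})_{\mathrm{red}}$ become isomorphic after adjoining formal variables.
\end{theo}
\begin{proof}
The formal schemes $\cW$ and $\cW^{\fl}$ have the same $\cO'$-points. By Proposition \ref{compare} it is enough to show that, if $x\in\cW^{\fl}$, no minimal prime of $\widehat\cO_{\cW^{\fl},x}$ contains $\varpi$.

Consider the completed local ring at $x$ of the $\cK^f$-torsor over $\prod_j\cH_j^{\fl}$. By Lemma \ref{count} and excellence, each of its irreducible components has dimension at least $1+f(\beta+d+\kappa)$. After imposing $f\beta$ equations, every component has dimension at least $1+f(d+\kappa)$. By Theorem \ref{dimension}, none lies in the special fiber.
\end{proof}

\subsection{The local model}\label{sec model}
Assume in this subsection that $\mu$ is strongly non-resonant. Let $\cB_j\subset\cB$ be the locus where the matrix $(G-1)/u$, taken modulo $q$, has characteristic polynomial $\chi_j$. It is $\cK$-stable and contains
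\[
D_j=(\gamma(q)/q)^{\mu_j}.
\]
As $\chi_j$ has distinct roots modulo $p$, the scheme $\cB_j$ is smooth over $\cO$. By Lemma \ref{normal}, the orbit map
\[
o_j:\cK\to\cB_j,\qquad g\mapsto D_j\cdot g,
\]
is surjective on points with values in $k$ and in $k[\epsilon]/(\epsilon^2)$. By equivariance it is surjective on tangent spaces at every point of the special fiber. So it is smooth and surjective after $p$-adic completion.

We call bases of $\overline M$ \emph{normalized} if $G_j\equiv D_j$ modulo $I$ for all $j$. They exist after enlarging $\F$. The point in Theorem \ref{theo2} is $z=(P_j\Lambda)_j$, computed in any such bases.

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $\bM'_j\subset\Gr$ be the fiber of $\cH_j$ over $D_{j-1}$, and let $\bM'=\prod_j\bM'_j$. Let $\cW'\subset\cW$ be the locus where $G_j=D_j$ for all $j$. Consider the maps of $p$-adic formal schemes
\[
\cW\longleftarrow\cW'\times\cK^f,\qquad \cW'\longrightarrow\bM',
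\]
given by change of bases and by forgetting the $b_j$. The first is the pullback of $\prod_jo_j$ along $\cW\to\prod_j\cB_j$. For the second, choose locally on $\bM'$ a basis of each $L_j/IL_j$. The matrix of $\phz(D_{j-1})\gamma$ in this basis is a point of $\cB_j$, and the possible $b_j$ are identified with the fiber of $o_j$ over it. So both maps are smooth and surjective.

By Proposition \ref{compare}, the rings $R^\mu_{\rhobar}$ and $(\widehat\cO_{\bM',z})_{\fl}$ therefore agree up to formal variables, and every closed point of the special fiber of $\bM'$ occurs as $z$. By excellence, it remains to show that the generic fiber of $\bM'_j$ has the same points as \eqref{model}.

Over $\overline E$, both $u$ and $\phz(q)$ are units of $\overline E[[q]]$, and
\[
\phz(D_{j-1})\gamma=\phz(q)^{-\mu_{j-1}}\circ\gamma\circ\phz(q)^{\mu_{j-1}} .
\]
So $L$ satisfies the monodromy condition if and only if $\phz(q)^{\mu_{j-1}}L$ is $\gamma$-stable. We have $\gamma(q)\equiv(1-p)q$ modulo $q^2$, and $1-p$ is not a root of unity. Hence $\overline E[[q]]$ has a uniformizer $t$ with $\gamma(t)=(1-p)t$. The $\gamma$-stable lattices are those which are graded by the powers of $t$. These are the lattices $gt^\nu\Lambda=gq^\nu\Lambda$ with $g\in\GL_n(\overline E)$. Finally, the condition on the characteristic polynomial says that $\nu=\mu_j$.
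\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo1}]
By Lemma \ref{triangular}, the scheme $\bM'_j\cap\Gr^{\mu_j}$ is locally defined in $\Gr^{\mu_j}$ by $\dim\Gr_k^{\mu_j}-d$ equations. The residue of $D_{j-1}$ has distinct eigenvalues, so by Lemma \ref{tangent} the tangent spaces of the special fiber have dimension at most $d$. By the Jacobian criterion, $\bM'_j\cap\Gr^{\mu_j}$ is smooth over $\cO$ along its special fiber. There it coincides with $\bM_j$, because $\Gr^{\mu_j}$ is open in its closure. If $\overline M$ has type $\mu$, then $z$ is thus a smooth point of $\bM$, and Theorem \ref{theo2} applies.
\end{proof}

\subsection{Ordinary lifts}
Call a crystalline representation \emph{ordinary} if its Newton and Hodge polygons agree.

\begin{cor}\label{ordinary}
Let $\mu$ be non-resonant. If one crystalline lift of $\rhobar$ of Hodge type $\mu$ is ordinary, then all of them are.
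\end{cor}
\begin{proof}
Let $M$ be the Wach module of a lift, and let $s_{j,a}$ be the sum of the $a$ smallest entries of $\mu_j$. The matrix $Q_{j,a}=q^{-s_{j,a}}\bigwedge^aP_j$ is integral. By Theorem \ref{berger}, the matrix of $\phz^{-f}$ on a component of $D_{\mathrm{cris}}$ is $P_1\cdots P_f$ evaluated at $u=0$. So the lift is ordinary if and only if, for every $a$, the trace of $Q_{1,a}\cdots Q_{f,a}$ at $u=0$ is a unit. This depends only on $\overline M$, which depends only on $\rhobar$.
\end{proof}

\begin{rmk}\label{sharp}
Take $K=\Qp$ and $\mu=(p-1,0)$, which is resonant and has distinct entries modulo $p$. Let $\rhobar$ be a sum of two distinct unramified characters. Either character can be lifted with weight $p-1$ and the other with weight $0$. The two resulting lifts give two different Wach modules of $\rhobar$ of type $\mu$. The trace of $\phz^{-1}$ on $D_{\mathrm{cris}}$ is an element of $R^\mu_{\rhobar}[1/p]$ with integral values, and its values at these two lifts are not congruent. Hence $R^\mu_{\rhobar}$ is not formally smooth. So both Theorem \ref{theo1} and Proposition \ref{unique} fail without \eqref{nonres}.
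\end{rmk}

\end{document}
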